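\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ini}{in}

\title[Fermi varieties for arbitrary period lattices]{Irreducibility of the Fermi variety for discrete Schr\"odinger operators with an arbitrary period lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H_0=-\Delta+V$ act on $\ell^2(\Z^d)$, $d\geq2$, where $V:\Z^d\to\C$ is periodic with respect to an arbitrary lattice $\Gamma\subset\Z^d$ of full rank. We prove that the Fermi variety is irreducible (modulo periodicity) outside an explicit finite set of energies, made of the averages of $V$ over diagonal hyperplanes. For $d\geq3$ we determine exactly the lattices for which every Fermi variety of every potential is irreducible, and for $d=2$ those for which only the mean of $V$ can be exceptional. In particular, the coprimality assumption in the irreducibility theorems of W.~Liu is necessary as well as sufficient. We also find the sharp bound for the number of components counted with multiplicity.

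As an application, super-exponentially decaying perturbations can create embedded eigenvalues only in the same finite set. Such eigenvalues do occur: in every dimension $d\geq 2$, a real $2\Z^d$-periodic potential changed at a single site can have one.
\end{abstract}

\maketitle

\section{Introduction and main results}

Whether the Fermi variety of a periodic operator is irreducible is an algebraic question with spectral consequences: it bears on embedded eigenvalues and on the shape of spectral band edges \cite{kv00,kv06,ksurvey,liu}. For Schr\"odinger operators on $\Z^d$ the answer is known when the periods are coprime. This paper treats all period lattices.

Let $d\geq2$, and let $\Gamma\subset\Z^d$ be a subgroup of finite index $Q$. Put $W=\Z^d/\Gamma$, and identify $\Gamma$-periodic functions with functions on $W$. For $V:W\to\C$ we consider
\[
H_0=-\Delta+V,\qquad (\Delta u)(n)=\sum_{j=1}^d\big(u(n+e_j)+u(n-e_j)\big).
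\]
We write $[V]$ for the mean of $V$ and $\Gamma^*\subset\R^d$ for the dual lattice.

\begin{definition}
The Fermi variety $F_\lambda(V)$ is the set of $k\in\C^d$ for which $H_0u=\lambda u$ has a solution $u\neq0$ with $u(n+\gamma)=e^{2\pi ik\cdot\gamma}u(n)$ for all $n\in\Z^d$ and $\gamma\in\Gamma$. An energy $\lambda\in\C$ is exceptional if $F_\lambda(V)/\Gamma^*$ is reducible. The set of exceptional energies is denoted by $\cE(V)$.
\end{definition}

The discrete form of a conjecture of Kuchment and Vainberg reads as follows.

\begin{conjecture}[{\cite[Conjecture 12]{kv00}, \cite[Conjecture 5.35]{ksurvey}}]\label{conj}
$\cE(V)$ is finite.
\end{conjecture}

Liu \cite{liu} proved it, in a strong form, under the assumption
\begin{equation}\label{coprime}
\Gamma=q_1\Z\oplus\cdots\oplus q_d\Z,\qquad \gcd(q_1,\dots,q_d)=1 .
\end{equation}
He showed that $\cE(V)=\emptyset$ for $d\geq3$. For $d=2$ he showed that $\cE(V)\subset\{[V]\}$, with at most two components at $[V]$. Assumption \eqref{coprime} excludes, for instance, every cubic lattice $q\Z^d$ with $q\geq2$.

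For a sign vector $\ep\in\{\pm1\}^d$ let $g_\ep\geq1$ be the generator of the group $\{\ep\cdot\gamma:\gamma\in\Gamma\}$, and put
\[
g=\gcd\{g_\ep:\ep\in\{\pm1\}^d\}.
\]
The hyperplanes $\ep\cdot n=\mathrm{const}$ divide $W$ into $g_\ep$ layers of equal size. The averages of $V$ over these layers are
\[
[V]_{\ep,m}=\frac{g_\ep}{Q}\sum_{n\in W,\ \ep\cdot n\equiv m\ (\mathrm{mod}\ g_\ep)}V(n),
\qquad \cA_\ep(V)=\{[V]_{\ep,m}:0\leq m<g_\ep\}.
\]
For $d=2$ we use the subscripts $\pm$ for $\ep=(1,\pm1)$. Define
\[
\cA(V)=\bigcap_{\ep}\cA_\ep(V)\quad(d\geq3),\qquad\qquad \cA(V)=\cA_+(V)\cup\cA_-(V)\quad(d=2).
\]
If $\Gamma=q_1\Z\oplus\cdots\oplus q_d\Z$, then $g_\ep=g=\gcd(q_1,\dots,q_d)$ for all $\ep$.

Our first two theorems prove Conjecture \ref{conj} for every lattice and locate the exceptional energies.

\begin{theorem}\label{thm3d}
Let $d\geq3$. For every $\Gamma$ and every $V:W\to\C$ we have $\cE(V)\subset\cA(V)$, so there are at most $\min_\ep g_\ep$ exceptional energies. At any energy, $F_\lambda(V)/\Gamma^*$ has at most $g$ irreducible components.
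\end{theorem}

\begin{theorem}\label{thm2d}
Let $d=2$. For every $\Gamma$ and every $V:W\to\C$ we have $\cE(V)\subset\cA(V)$, so there are at most $g_++g_-$ exceptional energies. At any energy, $F_\lambda(V)/\Gamma^*$ has at most $g_++g_-$ irreducible components.
\end{theorem}

Under \eqref{coprime} these are the theorems of \cite{liu}. One might hope that the conclusions of \cite{liu} hold verbatim for all lattices. They do not, and we can say exactly when they do. Call $\Gamma$ \emph{layered} if $g_\ep=Q$ for some $\ep$. This means that $\Gamma=\{n:\ep\cdot n\in Q\Z\}$, so that $V$ is a function of the single variable $\ep\cdot n$.

\begin{theorem}\label{class3}
Let $d\geq3$. Then $\cE(V)=\emptyset$ for all $V:W\to\C$ if and only if $g=1$ or $\Gamma$ is layered. If $g$ is even and $\Gamma$ is not layered, then some real potential has at least two exceptional energies.
\end{theorem}

\begin{theorem}\label{class2}
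Let $d=2$. Then $\cE(V)\subset\{[V]\}$ for all $V:W\to\C$ if and only if $g_+=g_-=1$. Any $\max(g_+,g_-)$ prescribed numbers are exceptional energies of a single potential, which is real if the numbers are.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The only layered rectangular lattice is $\Z^d$. Hence, for rectangular lattices in any dimension $d\geq2$, the conclusions of \cite{liu} hold for all potentials if and only if $\gcd(q_1,\dots,q_d)=1$.
\item For $d\geq 3$ and $\gcd(q_1,\dots,q_d)=2$, both bounds in Theorem \ref{thm3d} are attained by real potentials.
\item For $d\geq3$ some questions remain open. We do not know the largest possible number of exceptional energies when $\min_\ep g_\ep\geq3$. For odd $g>1$ the potentials used for Theorem \ref{class3} are complex. A real example exists for one such lattice (Theorem \ref{real}), but we do not know of one for $3\Z^3$.
\end{enumerate}
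\end{remark}

Before \cite{liu}, irreducibility of Fermi varieties was studied by compactification, by Gieseker, Kn\"orrer and Trubowitz \cite{gkt} for $d=2$ and by B\"attig \cite{bat} for $d=3$. Fillman, Liu and Matos extended Liu's method to Bloch varieties of finite-range operators \cite{flm1}, and bounded the number of components of a Fermi variety by the number of factors of its asymptotic terms \cite{flm2}. Faust and Lopez Garcia \cite{flg} recast this approach in terms of Newton polytopes and homothetic decompositions. Recently, Brysiewicz, Faust and Liu \cite{bfl} found a nonconstant real $3\Z\oplus5\Z$-periodic potential for which $[V]$ is exceptional, and Liu \cite{liu26} proved that the Bloch variety of a Schr\"odinger operator on $\R^d$ is irreducible. To our knowledge, the exceptional energies had not been located when \eqref{coprime} fails, and no reducible Fermi variety of $-\Delta+V$ on $\Z^d$ was known for $d\geq3$.

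Like \cite{liu,flm2,flg}, we start from the leading terms of the Floquet determinant at infinity. In direction $\ep$ the leading term is a $g_\ep$-th power, so it cannot detect irreducibility when $g_\ep>1$. The new step is to compute the \emph{next} term on the zero set of the leading one. It equals $\prod_m([V]_{\ep,m}-\lambda)$ times a nonzero quantity, and the argument of Eisenstein's criterion applies. For the converse statements we construct potentials whose Floquet eigenspaces are degenerate along a whole hypersurface, and then change them at one or two points of $W$.

We turn to applications. For real $V$, the spectrum of $H_0$ is the union of the ranges $[a_m,b_m]$ of the band functions $\lambda_m$, $1\leq m\leq Q$ (see Section \ref{Sflo}).

\begin{theorem}\label{app}
Let $V$ and $\lambda$ be real. Assume that $\lambda\notin\cA(V)$, or that $d\geq3$ and $g=1$.
\begin{enumerate}
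\item If $\lambda\in\{a_m,b_m\}$, then the level set $\{\lambda_m=\lambda\}$ has dimension at most $d-2$.
\item If $\lambda\in(a_m,b_m)$ and $v:\Z^d\to\C$ satisfies $v(n)=O(e^{-C|n|})$ for every $C>0$, then $\lambda$ is not an eigenvalue of $H_0+v$.
\end{enumerate}
\end{theorem}

The deduction of Theorem \ref{app} from irreducibility follows \cite{kv00,liu}. Filonov and Kachkovskiy \cite{fk} proved the bound in (1) at all band edges for the lattices that they call non-divisible. They also discuss degenerate band edges of potentials that are constant along diagonals, and we use such potentials for Theorem \ref{class2}.

Under \eqref{coprime}, Liu \cite{liu} showed that perturbations of size $O(e^{-|n|^\tau})$, $\tau>1$, create no embedded eigenvalues at all. This also fails without \eqref{coprime}.

\begin{theorem}\label{embed}
Let $d\geq2$ and $\Gamma=2\Z^d$. There are a real $\Gamma$-periodic $V$ and a real $v$ supported at the origin such that $0\in(a_m,b_m)$ for some $m$, and $0$ is an eigenvalue of $-\Delta+V+v$ with an exponentially decaying eigenfunction.
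\end{theorem}

Shipman \cite{shi} showed that reducible Fermi varieties can produce embedded eigenvalues for other periodic graph operators. Theorem \ref{embed} exhibits this mechanism for the standard Laplacian on $\Z^d$ with a scalar potential.

\section{Main results in algebraic form}\label{Smain}

For $z\in(\C^\star)^d$ define the operator $D_V(z)$ on $\C^W$ by
\[
(D_V(z)f)(n)=-\sum_{j=1}^d\big(z_jf(n+e_j)+z_j^{-1}f(n-e_j)\big)+V(n)f(n),
\]
and put $\cP_V(z,\lambda)=\det(D_V(z)-\lambda)$. Let $\cR$ be the span of the monomials $z^\gamma$, $\gamma\in\Gamma$. It is a Laurent polynomial ring in $d$ variables. Thus it has unique factorization, and its units are its monomials (a monomial may carry any nonzero coefficient). We recall in Section \ref{Sflo} that $\cP_V(\cdot,\lambda)\in\cR$, and that its distinct irreducible factors in $\cR$ correspond to the components of $F_\lambda(V)/\Gamma^*$. Theorems \ref{thm3d} and \ref{thm2d} are therefore contained in the next statement.

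\begin{theorem}\label{alg}
If $\lambda\notin\cA(V)$, then $\cP_V(\cdot,\lambda)$ is irreducible in $\cR$. For every $\lambda$, the number of its irreducible factors, counted with multiplicity, is at most $g$ if $d\geq3$ and at most $g_++g_-$ if $d=2$.
\end{theorem}

\begin{theorem}\label{sharp}
For every $d\geq2$ and every $\Gamma$, the bound on the number of factors in Theorem \ref{alg} is attained by some $V:W\to\C$ at $\lambda=0$.
\end{theorem}

Real potentials with exceptional energies are not confined to even $g$.

\begin{theorem}\label{real}
The lattice $\Gamma=6\Z^3+\Z(3,3,3)$ has $g=3$, and some real $\Gamma$-periodic potential has an exceptional energy.
\end{theorem}

Here is a reducible example that can be checked by hand.

\begin{remark}\label{example}
Let $\Gamma=2\Z^3$. Let $V$ equal $1$ at $0$ and $e_1$, $-1$ at $e_2$, and $0$ on the rest of $W$. With $s_j=(z_j+z_j^{-1})^2$ and $\Theta=s_1^2+s_2^2+s_3^2-2(s_1s_2+s_1s_3+s_2s_3)$,
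\[
\cP_V(z,0)=\Theta\,(\Theta-s_1+s_2).
\]
\end{remark}

Sections \ref{Sflo} and \ref{Sprep} contain the Floquet theory and the lemmas behind Theorem \ref{alg}, which is proved in Section \ref{Salg}. Section \ref{Ssharp} contains all constructions of reducible Fermi varieties. The applications are proved in Section \ref{Sapp}.

\section{Discrete Floquet--Bloch transform}\label{Sflo}

For $f\in\C^W$ we have $H_0(z^nf(n))=z^n(D_V(z)f)(n)$. Hence, with $z_j=e^{2\pi ik_j}$, the kernel of $D_V(z)-\lambda$ is isomorphic to the space of solutions in the definition of $F_\lambda(V)$. Note also that $D_V(z)^T=D_V(z^{-1})$.

Let $G=\{\rho\in(\C^\star)^d:\rho^\gamma=1\text{ for all }\gamma\in\Gamma\}$. This group has order $Q$ and acts on $(\C^\star)^d$ by coordinatewise multiplication. The characters $\chi_\rho(n)=\rho^n$, $\rho\in G$, form an orthogonal basis of $\C^W$, and
\[
\chi_\rho^{-1}D_V(z)\chi_\rho=D_V(\rho z).
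\]
So $\cP_V(\cdot,\lambda)$ is $G$-invariant, that is, it lies in $\cR$. The ring $\cR$ is the coordinate ring of the torus $(\C^\star)^d/G\cong\C^d/\Gamma^*$, and $F_\lambda(V)/\Gamma^*$ is the zero set of $\cP_V(\cdot,\lambda)$ in this torus. Algebraic and analytic irreducible components of an algebraic set coincide, which gives the correspondence stated in Section \ref{Smain}.

Put
\[
L_\ep(z)=\sum_{j=1}^dz_j^{\ep_j},\qquad E(z)=\sum_{j=1}^d(z_j+z_j^{-1})=L_\ep(z)+L_{-\ep}(z).
\]
In the basis $\{\chi_\rho\}$,
\begin{equation}\label{fourier}
D_V(z)-\lambda=-\operatorname{diag}\big(E(\rho z)\big)_{\rho\in G}+B,
\end{equation}
where $B$, the matrix of multiplication by $V-\lambda$, does not depend on $z$. For the zero potential $\mathbf 0$ this gives
\begin{equation}\label{free}
\cP_{\mathbf 0}(z,0)=(-1)^Q\prod_{\rho\in G}E(\rho z).
\end{equation}

Let $\T^d=\{z:|z_1|=\dots=|z_d|=1\}$. If $V$ is real and $z\in\T^d$, then $D_V(z)$ is Hermitian, and its eigenvalues $\lambda_1(z)\leq\dots\leq\lambda_Q(z)$ are the band functions. For $u\in\ell^2(\Z^d)$ the Floquet--Bloch transform
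\[
\hat u(z)(x)=\sum_{n\in x+\Gamma}u(n)z^{-n},\qquad x\in W,
\]
belongs to $L^2(\T^d;\C^W)$ and satisfies $\widehat{H_0u}(z)=D_V(z)\hat u(z)$.

\section{Preparations}\label{Sprep}

Fix $V$ and $\lambda$, and write $\cP=\cP_V(\cdot,\lambda)$. For $\ell\in\Z^d$, give $z^a$ the $\ell$-degree $\ell\cdot a$. For a nonzero Laurent polynomial $f$, let $\deg_\ell f$ be the largest $\ell$-degree of its terms, and let $\ini_\ell f$ be the sum of the terms of that degree. On products, $\deg_\ell$ is additive and $\ini_\ell$ is multiplicative. Every nonzero $f\in\cR$ has an expansion
\begin{equation}\label{expand}
f=f^{(0)}+f^{(1)}+\cdots,\qquad f^{(0)}=\ini_\ep f,
\end{equation}
where $f^{(i)}$ is $\ep$-homogeneous of degree $\deg_\ep f-ig_\ep$.

The polynomial $L_\ep$ is a linear form in the variables $z_j^{\ep_j}$ with at least two terms, so it is prime in $\C[z_1^{\pm1},\dots,z_d^{\pm1}]$. For $\rho\in G$, the prime $L_\ep(\rho z)$ is an associate of $L_\ep(z)$ exactly when $\rho_j^{\ep_j}$ is independent of $j$. These $\rho$ form the subgroup
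\[
G_\ep=\{(\omega^{\ep_1},\dots,\omega^{\ep_d}):\omega^{g_\ep}=1\}
\]
of order $g_\ep$. In particular, we may fix $\zeta\in(\C^\star)^d$, depending on $\ep$, such that
\[
L_\ep(\rho\zeta)=0\ \text{ for }\rho\in G_\ep,\qquad L_\ep(\rho\zeta)\neq0\ \text{ for }\rho\in G\setminus G_\ep .
\]

\begin{lemma}\label{key}
We have $\deg_\ep\cP=Q$ and
\begin{align}
\cP^{(0)}(z)&=(-1)^Q\prod_{\rho\in G}L_\ep(\rho z),\label{top}\\
\cP^{(1)}(\zeta)&=\prod_{m=0}^{g_\ep-1}\big([V]_{\ep,m}-\lambda\big)\prod_{\rho\in G\setminus G_\ep}\big(-L_\ep(\rho\zeta)\big).\label{next}
\end{align}
\end{lemma}

\begin{proof}
Write $t^\ep z=(t^{\ep_1}z_1,\dots,t^{\ep_d}z_d)$. At the point $t^\ep z$, the diagonal matrix in \eqref{fourier} has entries $-tL_\ep(\rho z)-t^{-1}L_{-\ep}(\rho z)$. Letting $t\to\infty$ gives $\deg_\ep\cP=Q$ and \eqref{top}.

Now take $z=\zeta$. Since $\cP^{(0)}(\zeta)=0$,
\[
\cP^{(1)}(\zeta)=\lim_{t\to\infty}t^{-(Q-g_\ep)}\cP(t^\ep\zeta).
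\]
Divide by $t$ each of the $Q-g_\ep$ rows of \eqref{fourier} indexed by $G\setminus G_\ep$. As $t\to\infty$, the resulting matrix converges to a block triangular one. One diagonal block is $\operatorname{diag}(-L_\ep(\rho\zeta))_{\rho\notin G_\ep}$. The other is the principal submatrix of $B$ indexed by $G_\ep$.

This submatrix represents the orthogonal compression of $V-\lambda$ to the span of $\{\chi_\rho:\rho\in G_\ep\}$, which is the space of functions of $\ep\cdot n\bmod g_\ep$. The indicator of the $m$-th layer is an eigenvector of the compression with eigenvalue $[V]_{\ep,m}-\lambda$. This proves \eqref{next}.
\end{proof}

Let $f$ be a divisor of $\cP$ in $\cR$, and let $\nu_\ep(f)$ be the multiplicity of $L_\ep$ in $\ini_\ep f$. The polynomial $\ini_\ep f$ is $G$-invariant and divides \eqref{top}. Therefore
\begin{equation}\label{inf}
\ini_\ep f=\text{monomial}\cdot\prod_{\rho\in G/G_\ep}L_\ep(\rho z)^{\nu_\ep(f)},
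\end{equation}
where $\rho$ runs over coset representatives. The function $\nu_\ep$ is additive on products, and $\nu_\ep(\cP)=g_\ep$.

\begin{lemma}\label{eis}
Suppose that $\cP=fh$ in $\cR$ with $\nu_\ep(f)\geq1$ and $\nu_\ep(h)\geq1$. Then $\lambda\in\cA_\ep(V)$.
\end{lemma}

\begin{proof}
By \eqref{expand}, $\cP^{(1)}=f^{(0)}h^{(1)}+f^{(1)}h^{(0)}$. Both $f^{(0)}$ and $h^{(0)}$ vanish at $\zeta$. Hence $\cP^{(1)}(\zeta)=0$, and \eqref{next} gives the claim.
\end{proof}

Call two sign vectors adjacent if they differ in exactly one coordinate. The next lemma says, for $d\geq3$, that the Newton polytope of a factor is homothetic to that of $\cP$. The use of homothety in this context is due to \cite{flg}.

\begin{lemma}\label{homo}
Let $f$ divide $\cP$ in $\cR$.
\begin{enumerate}
\item If $d\geq3$, then $\theta(f)=\nu_\ep(f)/g_\ep$ is independent of $\ep$, and $\theta(f)>0$ unless $f$ is a unit.
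\item If $d=2$, the vectors $\ep,\ep'$ are adjacent, and $\nu_\ep(f)=0$, then $f=\ini_{\ep'}f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ep,\ep'$ differ only in the coordinate $j$. For any nonzero Laurent polynomial, $\deg_{\ep+\ep'}\leq\deg_\ep+\deg_{\ep'}$, with equality exactly when some term maximizes both degrees. Equality holds for $\cP$, which by \eqref{top} contains $z_i^{\ep_iQ}$ for $i\neq j$. By additivity, equality holds for $f$ as well. Hence
\begin{equation}\label{commute}
\ini_{\ep'}\ini_\ep f=\ini_{\ep+\ep'}f=\ini_\ep\ini_{\ep'}f .
\end{equation}

(1) For $d\geq3$, the polynomial $\ini_{\ep'}L_\ep(\rho z)=\sum_{i\neq j}(\rho_iz_i)^{\ep_i}$ is again prime. By \eqref{inf}, the left side of \eqref{commute} has $Q\nu_\ep(f)/g_\ep$ prime factors with multiplicity, and the right side has $Q\nu_{\ep'}(f)/g_{\ep'}$. Any two sign vectors are joined by a chain of adjacent ones, so $\theta(f)$ is well defined.

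If $\theta(f)=0$, then every $\ini_\ep f$ is a monomial, and by \eqref{commute} these monomials coincide. From $\ini_\ep f=\ini_{-\ep}f$ we see that $f$ is $\ep$-homogeneous. So $f=\ini_\ep f$ is a unit.

(2) Here $\ini_\ep f$ is a monomial, and both $\ep'$ and $-\ep'$ are adjacent to $\ep$. By \eqref{commute}, this monomial is a term of both $\ini_{\ep'}f$ and $\ini_{-\ep'}f$. Thus $f$ is $\ep'$-homogeneous.
\end{proof}

\section{Proof of Theorem \ref{alg}}\label{Salg}

\begin{proof}[\bf Proof of Theorem \ref{alg}]
By \eqref{top}, $\cP$ is neither zero nor a unit.

{\bf Case 1}: $d\geq3$. Suppose that $\cP=fh$ with $f,h$ non-units. By Lemma \ref{homo}, $\nu_\ep(f)\geq1$ and $\nu_\ep(h)\geq1$ for every $\ep$. Lemma \ref{eis} then gives $\lambda\in\cA_\ep(V)$ for every $\ep$.

For any non-unit divisor $f$, all the numbers $\theta(f)g_\ep$ are positive integers. Hence so is $\theta(f)g$, and $\theta(f)\geq1/g$. Since $\theta$ is additive and $\theta(\cP)=1$, there are at most $g$ factors.

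{\bf Case 2}: $d=2$. Let $f$ be a non-unit divisor with $\nu_+(f)=0$. By Lemma \ref{homo}, $f=\ini_-f$, so \eqref{inf} shows that $\nu_-(f)\geq1$ and that $L_-$ divides $f$. In particular, every non-unit divisor has $\nu_++\nu_-\geq1$, and there are at most $g_++g_-$ factors.

Suppose that $\cP=fh$ with $f,h$ non-units. If $\nu_+(f)$ and $\nu_+(h)$ are both positive, then $\lambda\in\cA_+(V)$ by Lemma \ref{eis}. Otherwise $L_-$ divides $\cP$, as we have just seen. It then divides every $(1,-1)$-homogeneous component of $\cP$, and \eqref{next} gives $\lambda\in\cA_-(V)$.
\end{proof}

\section{Proof of Theorems \ref{class3}, \ref{class2}, \ref{sharp} and \ref{real}}\label{Ssharp}

For $x\in W$, let $\delta_x\in\C^W$ be the indicator of $x$. We write $\one=(1,\dots,1)$.

\begin{proof}[\bf Proof of Theorem \ref{class2}]
If $g_+=g_-=1$, then $\cA(V)=\{[V]\}$ and Theorem \ref{thm2d} applies.

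Now fix $\ep$, and let $V$ take an arbitrary constant value $t_m$ on the $m$-th layer, $0\leq m<g_\ep$. Since $d=2$, the polynomials $L_\ep$ and $L_{-\ep}$ have the same zeros. At such a zero, $D_{\mathbf 0}(z)$ annihilates every function of $\ep\cdot n\bmod g_\ep$. So the indicator of the $m$-th layer is an eigenvector of $D_V(z)$ with eigenvalue $t_m$, and $L_\ep$ divides $\cP_V(\cdot,t_m)$.

If $t_m$ were not exceptional, every prime factor of $\cP_V(\cdot,t_m)$ would be some $L_\ep(\rho z)$, and $\cP_V(\cdot,t_m)$ would be $\ep$-homogeneous. This contradicts $\deg_{\ep}\cP_V=\deg_{-\ep}\cP_V=Q$. Hence all the $t_m$ are exceptional. When $g_\ep\geq2$ they can be chosen distinct, and then one of them differs from $[V]$.
\end{proof}

In the lemmas below $d\geq3$. By Theorem \ref{alg} for $\Gamma=\Z^d$, the polynomial $E$ is prime. Hence \eqref{free} gives $0\notin\cE(\mathbf 0)$ for every $\Gamma$.

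\begin{lemma}\label{rigid}
Suppose that $\cP_V(\cdot,0)$ and $\cP_U(\cdot,0)$ vanish on a common hypersurface and that $0\notin\cE(V)\cup\cE(U)$. Then $\cP_V(\cdot,0)=\cP_U(\cdot,0)$.
\end{lemma}

\begin{proof}
Each polynomial is a unit times a power of the same irreducible $f\in\cR$. By \eqref{top} they have the same initial form $\ini_\ep$, which is not a monomial. So the exponents agree, and then so do the units.
\end{proof}

Let $Z_r(U)=\{z\in(\C^\star)^d:\dim\ker D_U(z)\geq r\}$. This is a $G$-invariant algebraic set. If it has dimension $d-1$, it contains the zero set of an irreducible $f\in\cR$. In that case $f^r$ divides $\cP_U(\cdot,0)$, because the determinant vanishes to order at least $r$ at each point of $Z_r(U)$.

\begin{lemma}\label{perturb}
If $Z_3(U)$ has dimension $d-1$, then $0\in\cE(U+a\delta_x+b\delta_y)$ for some $x,y\in W$ and $a,b\in\R$.
\end{lemma}

\begin{proof}
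Let $V=U+a\delta_x+b\delta_y$ with $x\neq y$. For $z\in Z_3(U)$, some nonzero element of $\ker D_U(z)$ vanishes at $x$ and $y$, and it lies in $\ker D_V(z)$. So $\cP_V(\cdot,0)$ vanishes on $Z_3(U)$.

If the lemma were false, Lemma \ref{rigid} would give $\cP_V(\cdot,0)=\cP_U(\cdot,0)$ for all $x,y,a,b$. In terms of the matrix of rational functions $R=D_U(z)^{-1}$, this says
\[
(1+aR_{xx})(1+bR_{yy})-abR_{xy}R_{yx}=1 .
\]
Hence $R_{xx}=0$ and $R_{xy}R_{yx}=0$ for all $x\neq y$. Since $R_{yx}(z)=R_{xy}(z^{-1})$, we obtain $R=0$, which is absurd.
\end{proof}

We need two facts about dimension one. For an $r$-periodic $w:\Z\to\C$, let $J_w(t)$ be the $r\times r$ matrix defined like $D_V(z)$, with $d=1$. Expanding the determinant gives
\[
\det(\mu-J_w(t))=p_w(\mu)-(-1)^r(t^r+t^{-r}),
\]
where $p_w$ is monic of degree $r$ and independent of $t$. Next, a theorem of Friedland \cite{fri} states that any complex $r\times r$ matrix can be given any prescribed monic characteristic polynomial of degree $r$ by adding a complex diagonal matrix. Applying it at $t=1$, we see that every monic polynomial of degree $r$ equals $p_w$ for some $w$.

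\begin{lemma}\label{separable}
Let $N\geq1$, and suppose that $r=N$ or $r=N/2$ is an integer. Assume that $r$ divides every $\gamma_j$ and $N$ divides $\one\cdot\gamma$, for all $\gamma\in\Gamma$. Let $w$ be $r$-periodic with $p_w(\mu)=\mu^r+c$, where $c=0$ if $r=N/2$. Then, for $U(n)=\sum_jw(n_j)$, the set $Z_N(U)$ has dimension $d-1$.
\end{lemma}

\begin{proof}
Consider the points $z$ for which there are $\mu_1,\dots,\mu_d$ with
\[
\mu_1+\dots+\mu_d=0,\qquad\mu_1\neq0,\qquad\mu_j^r+c=(-1)^r(z_j^r+z_j^{-r}).
\]
Each $\mu$ gives a finite nonempty set of $z$, and each $z$ comes from finitely many $\mu$. So these points form a set of dimension $d-1$. Fix one of them.

Let $\xi^N=1$. Either $\xi^r=1$, or $\xi^r=-1$ and $c=0$. In both cases $\xi\mu_j$ is an eigenvalue of $J_w(\xi z_j)$. So there is $\psi_{j,\xi}\neq0$ on $\Z$ with
\[
(-\Delta+w)\psi_{j,\xi}=\xi\mu_j\psi_{j,\xi},\qquad\psi_{j,\xi}(m+r)=(\xi z_j)^r\psi_{j,\xi}(m).
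\]
The function $u_\xi(n)=\prod_j\psi_{j,\xi}(n_j)$ solves $(-\Delta+U)u_\xi=0$. It also satisfies
\[
u_\xi(n+\gamma)=\xi^{\one\cdot\gamma}z^\gamma u_\xi(n)=z^\gamma u_\xi(n),\qquad\gamma\in\Gamma.
\]
The $N$ functions $u_\xi$ are eigenfunctions of $-\Delta+w$ in the variable $n_1$ with distinct eigenvalues $\xi\mu_1$, so they are independent. Thus $z\in Z_N(U)$. Finally $\dim Z_N(U)<d$, since $\cP_U(\cdot,0)\neq0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
For $d=2$ take $V=\mathbf 0$. Here $E$ is a monomial times $L_+L_-$. By \eqref{free}, $\cP_{\mathbf 0}(\cdot,0)$ is a monomial times $h_+^{g_+}h_-^{g_-}$, where $h_\pm=\prod_{\rho\in G/G_\pm}L_\pm(\rho z)$. The group $G$ acts on $h_\pm$ by a character, so a monomial multiple of $h_\pm$ lies in $\cR$. This gives $g_++g_-$ factors.

For $d\geq3$, let $r=g$ if $g$ is odd and $r=g/2$ if $g$ is even. For $\gamma\in\Gamma$, the number $g$ divides every $\ep\cdot\gamma$. Hence $g$ divides $2\gamma_j$, and $r$ divides $\gamma_j$. Choose $w$ with $p_w(\mu)=\mu^r$. Lemma \ref{separable} with $N=g$ gives a potential $U$ such that
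\begin{equation}\label{Zg}
\dim Z_g(U)=d-1 .
\end{equation}
So $\cP_U(\cdot,0)$ is divisible by the $g$-th power of an irreducible element of $\cR$.
\end{proof}

\begin{lemma}\label{even}
If $g$ is even and $\Gamma$ is not layered, then $\{1,-1\}\subset\cE(V)$ for some real $V$.
\end{lemma}

\begin{proof}
Since $g$ is even, $-\one\in G$, and $W$ splits into even and odd points according to the parity of $\one\cdot n$. Let $W_o$ be the set of the $Q/2$ odd points. We have $D_{\mathbf 0}(z)^{-1}_{xy}=K(x-y)$, where
\[
K(n)=-\frac1Q\sum_{\rho\in G}\frac{\rho^n}{E(\rho z)} .
\]
As $E(-z)=-E(z)$, the rational function $K(n)$ is zero for even $n$. Put $\phi(n)=K(n)K(-n)$.

\emph{Step 1: $\phi$ is not constant on $W_o$.} There is $\sigma\in G$ such that $\sigma_j+\sigma_j^{-1}$ depends on $j$. Otherwise, for each $j$, the group $G$ would be the union of its subgroups $\{\rho_j=\rho_1\}$ and $\{\rho_j=\rho_1^{-1}\}$, and hence equal to one of them. This would give $G=G_\ep$ for some $\ep$, so $\Gamma$ would be layered. In particular $\sigma\neq\pm\one$.

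By orthogonality of characters,
\begin{equation}\label{phihat}
\sum_{n\in W}\phi(n)\sigma^n=\frac1Q\sum_{\rho\in G}\frac1{E(\rho z)E(\sigma\rho z)} .
\end{equation}
The prime $E(\rho z)$ is an associate of $E(z)$ only for $\rho=\pm\one$. So only the terms $\rho=\pm\one,\pm\sigma^{-1}$ have a pole along $\{E=0\}$, and their sum is
\[
\frac{2\sum_j(\sigma_j+\sigma_j^{-1})(z_j+z_j^{-1})}{Q\,E(z)E(\sigma z)E(\sigma^{-1}z)} .
\]
By the choice of $\sigma$, the numerator does not vanish identically on $\{E=0\}$. Thus \eqref{phihat} is nonzero. If $\phi$ were constant on $W_o$, it would be a combination of $\chi_{\one}$ and $\chi_{-\one}$, and \eqref{phihat} would vanish.

\emph{Step 2: a determinant identity.} Let $Y$ be a potential supported on $W_o$. Then $YD_{\mathbf 0}^{-1}Y=0$. It follows that $\det D_Y=\det D_{\mathbf 0}$ and $D_Y^{-1}=D_{\mathbf 0}^{-1}-D_{\mathbf 0}^{-1}YD_{\mathbf 0}^{-1}$. The formula for a rank one perturbation gives
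\begin{equation}\label{rankone}
\cP_{Y+a\delta_0}(z,0)=\cP_{\mathbf 0}(z,0)\Big(1-a\sum_{n\in W_o}Y(n)\phi(n)\Big).
\end{equation}
For odd $n$, the function $K(n)+2/(QE)$ has no pole along $\{E=0\}$. So the double pole of $\phi(n)$ there is the same for all $n\in W_o$. If $\sum_nY(n)=0$, the bracket in \eqref{rankone} therefore has at most a simple pole along $\{E=0\}$. Since $E^2$ divides $\cP_{\mathbf 0}(\cdot,0)$, the polynomial \eqref{rankone} is then divisible by $E$. By Lemma \ref{rigid},
\begin{equation}\label{criterion}
0\in\cE(Y+a\delta_0)\quad\text{whenever}\quad\sum_nY(n)=0\ \text{ and }\ a\sum_nY(n)\phi(n)\neq0 .
\end{equation}

\emph{Step 3: the potential.} By Step 1, there is $y\in W_o$ such that $\phi(y)$ differs from the mean of $\phi$ over $W_o$. Let
\[
V=\chi_{-\one}-Q\delta_0+Q\delta_y .
\]
Then $V-1=Y-Q\delta_0$ with $Y=Q\delta_y-2\sum_{n\in W_o}\delta_n$. Criterion \eqref{criterion} gives $1\in\cE(V)$. Moreover $V(y-n)=-V(n)$. So the map $u(n)\mapsto(-1)^{\one\cdot n}u(y-n)$, with $y$ lifted to $\Z^d$, shows that $F_{-1}(V)=-F_1(V)$. Hence $-1\in\cE(V)$ as well.
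\end{proof}

For $\Gamma=2\Z^3$ one finds $\cP_{\mathbf 0}(z,0)=\Theta^2$ and $\phi(e_j)=(s_j\Theta+4s_1s_2s_3)/\Theta^2$. Remark \ref{example} is then the case $a=1$, $Y=\delta_{e_1}-\delta_{e_2}$ of \eqref{rankone}.

\begin{lemma}\label{layered}
If $\Gamma$ is layered, then $g\leq2$, and $\cE(V)=\emptyset$ for every $V$.
\end{lemma}

\begin{proof}
Let $g_\ep=Q$, so that $G=G_\ep$, and fix $\ep'\neq\pm\ep$. Then $G_{\ep'}=G\cap\{\pm\one\}$, so $g$ divides $\gcd(Q,2)$.

Suppose that $\cP=\cP_V(\cdot,\lambda)=fh$ with $f,h$ non-units. By Section \ref{Salg}, $g=2$, $Q=2N$ is even, and $\theta(f)=\theta(h)=1/2$. Write $L=L_\ep$ and $\bar L=L_{-\ep}$. By \eqref{inf}, $\ini_\ep f$ and $\ini_{-\ep}f$ are monomial multiples of $L^N$ and $\bar L^N$. For $d\geq3$ these are not associates. So $f$ is not $\ep$-homogeneous, and neither is $h$.

The $\ep$-degrees of the terms of $\cP$ range from $-Q$ to $Q$, and all $\ep$-degrees in $\cR$ are multiples of $Q$. Hence $f$ and $h$ each have exactly two homogeneous components. By \eqref{top}, $\ini_\ep\cP=-L^Q$ and $\ini_{-\ep}\cP=-\bar L^Q$. Multiplying out $fh$, we find a monomial $\eta$ such that
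\[
\cP=-L^Q-\bar L^Q-(\eta+\eta^{-1})(L\bar L)^N .
\]
On the other hand, by \eqref{free}, there is a constant $c$ such that
\[
\cP_{\mathbf 0}(\cdot,0)=\prod_{\omega^Q=1}(\omega L+\omega^{-1}\bar L)=-L^Q-\bar L^Q+c\,(L\bar L)^N .
\]
So $\cP_{\mathbf 0}(\cdot,0)-\cP=(\eta+\eta^{-1}+c)(L\bar L)^N$.

If this were nonzero, its $\ep'$-degree would be at least $Q$. Indeed, $\deg_{\ep'}(L\bar L)=2$, and the exponents of $\eta+\eta^{-1}+c$ are symmetric about the origin. But by Lemma \ref{key} the two polynomials have the same terms of $\ep'$-degree at least $Q$. Therefore $\cP=\cP_{\mathbf 0}(\cdot,0)$, whose zero set modulo $G$ is irreducible.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{class3}]
If $g=1$ or $\Gamma$ is layered, apply Theorem \ref{thm3d} or Lemma \ref{layered}. If $g$ is even and $\Gamma$ is not layered, apply Lemma \ref{even}. If $g\geq3$ is odd, then \eqref{Zg} and Lemma \ref{perturb} give a potential with an exceptional energy.
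\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{real}]
Here $g_\ep=3$ for all $\ep$. For the $6$-periodic sequence $w=(\alpha,\beta,0,-\alpha,-\beta,0)$, expansion of the determinant gives
\[
p_w(\mu)=\mu^6-(\alpha^2+\beta^2+6)\mu^4+(\alpha^2\beta^2+2\alpha^2+2\beta^2-2\alpha\beta+9)\mu^2-(\alpha-\beta)^2-2 .
\]
Take $\alpha=i(\sqrt2+1)$ and $\beta=i(\sqrt2-1)$. Then $\alpha^2+\beta^2=-6$ and $\alpha\beta=-1$, so $p_w(\mu)=\mu^6+2$.

Let $U(n)=\sum_jw(n_j)$, and apply Lemma \ref{separable} to the lattice $6\Z^3$ with $N=r=6$. For $z$ in a two-dimensional set, the equation $(-\Delta+U)u=0$ has six independent solutions with $u(n+\gamma)=z^\gamma u(n)$ for $\gamma\in6\Z^3$. Multiplying these solutions by $-i$ on the odd sites turns them into solutions for the potential
\[
\tilde U(n)=-i(-1)^{\one\cdot n}U(n).
\]
This potential is real. It is $\Gamma$-periodic, because $w(m+3)=-w(m)$.

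The shift by $(3,3,3)$ acts on the space of all such solutions for $\tilde U$, and its square is the scalar $z^{(6,6,6)}$. So one of its eigenspaces, with eigenvalue $\pm z^{(3,3,3)}$, has dimension at least $3$. For the lattice $\Gamma$, this means that $z$ or $-z$ lies in $Z_3(\tilde U)$. Hence $Z_3(\tilde U)$ has dimension $2$, and Lemma \ref{perturb} yields a real potential with an exceptional energy.
\end{proof}

\section{Proof of Theorems \ref{app} and \ref{embed}}\label{Sapp}

\begin{proof}[\bf Proof of Theorem \ref{app}]
By Theorem \ref{alg}, $\cP=\cP_V(\cdot,\lambda)$ is irreducible in $\cR$. The map $(\C^\star)^d\to(\C^\star)^d/G$ is an unramified covering. So $\cP$ is square-free on $(\C^\star)^d$, and $G$ permutes the components of $\{\cP=0\}$ transitively. In particular, $\Sigma=\{\cP=0,\nabla\cP=0\}$ has complex dimension at most $d-2$, and $\Sigma\cap\T^d$ has real dimension at most $d-2$.

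(1) Let $z\in\T^d$ and $\lambda_m(z)=\lambda$. If $\lambda$ is a multiple eigenvalue of the Hermitian matrix $D_V(z)$, then the adjugate of $D_V(z)-\lambda$ vanishes, and so $\nabla\cP(z)=0$. If it is simple, then $\lambda_m$ is analytic near $z$ and has an extremum there, and again $\nabla\cP(z)=0$. Thus the level set lies in $\Sigma\cap\T^d$.

(2) Let $u\in\ell^2(\Z^d)$ satisfy $(H_0+v)u=\lambda u$, and put $\psi=-vu$. Then $\hat\psi$ is holomorphic on $(\C^\star)^d$. On $\T^d$ we have
\[
\hat u=\Psi/\cP,\qquad\text{where}\quad\Psi=\operatorname{adj}(D_V-\lambda)\,\hat\psi .
\]
The set $\{\lambda_m=\lambda\}$ disconnects $\T^d$, so it contains a point outside $\Sigma$. Since $\cP$ is real on $\T^d$, its zeros in $\T^d$ near this point form a real analytic hypersurface, on which $\cP$ vanishes to first order. As $\hat u\in L^2$, the function $\Psi$ vanishes on this hypersurface. It therefore vanishes on a whole component of $\{\cP=0\}$. Because $\Psi(\rho z)=\chi_\rho^{-1}\Psi(z)$, it vanishes on every component.

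Hence $\hat u$ extends holomorphically to $(\C^\star)^d$, and $u(n)=O(e^{-C|n|})$ for every $C>0$. The equation at the site $n+e_1$ expresses $u(n)$ as a combination, with bounded coefficients, of $2d$ values of $u$ at sites with first coordinate at least $n_1+1$. Iterating, we find $C_0$ such that
\[
|u(n)|\leq C_0^{\,l}\sup_{n_1'\geq n_1+l}|u(n')|\qquad\text{for all }l\geq 1.
\]
Letting $l\to\infty$ gives $u=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{embed}]
Let $\kappa=(1,\dots,1,1-d)$, let $M$ be large, and put
\[
U(n)=M\sum_{j=1}^d\kappa_j(-1)^{n_j},\qquad V=U+\delta_0\qquad\text{on }W=(\Z/2\Z)^d .
\]
For $z\in\T^d$ let $c_j=z_j+z_j^{-1}\in[-2,2]$. Then $D_U(z)=\sum_jA_j$, where $A_j$ acts in the variable $n_j$ by the matrix
\[
\begin{pmatrix}M\kappa_j&-c_j\\-c_j&-M\kappa_j\end{pmatrix}.
\]
Its eigenvalues are $\pm\mu_j$, where
\[
\mu_j=M\kappa_j\Big(1+\frac{c_j^2}{M^2\kappa_j^2}\Big)^{1/2}=M\kappa_j+\frac{c_j^2}{2M\kappa_j}+O(M^{-3}).
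\]
Thus
\[
D_U(z)=\sum_{s\in\{\pm1\}^d}(s\cdot\mu)\,\Pi_s,\qquad\Pi_s=\prod_{j=1}^d\frac12\Big(1+\frac{s_jA_j}{\mu_j}\Big).
\]
The rank one projections $\Pi_s$ are real matrices, real analytic in $z\in\T^d$. As $M\to\infty$, $\Pi_s$ converges uniformly to the projection onto $\delta_n$, where $(-1)^{n_j}=s_j$.

For $s\neq\pm\one$ we have $|s\cdot\kappa|\geq2$, so $|s\cdot\mu|\geq M$. The two remaining eigenvalues are $\pm\varphi$, with
\[
\varphi=\sum_j\mu_j=\frac1{2M}\Big(c_1^2+\dots+c_{d-1}^2-\frac{c_d^2}{d-1}\Big)+O(M^{-3}).
\]
For large $M$, the function $\varphi$ is uniformly small and takes both signs on $\T^d$. Define
\[
f_z=\Big(\Pi_{\one}-\Pi_{-\one}+\varphi\sum_{s\neq\pm\one}\frac{\Pi_s}{s\cdot\mu}\Big)\delta_0,\qquad\beta(z)=f_z(0).
\]
Then $D_Uf_z=\varphi\,\delta_0$, and $\beta\to1$ uniformly as $M\to\infty$. Fix $M$ so large that also $\beta>0$ and $\varphi+\beta>0$ on $\T^d$. We have $D_Vf_z=(\varphi+\beta)\delta_0$. Put
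\[
u(n)=\int_{\T^d}\frac{z^nf_z(n)}{\varphi(z)+\beta(z)}\,dz,\qquad n\in\Z^d,
\]
where $dz$ is the normalized Haar measure. The function $f_z/(\varphi+\beta)$ is real analytic in $z$, so $u$ decays exponentially. Also $u(0)>0$, and
\[
(H_0u)(n)=\delta_0(n+\Gamma)\int_{\T^d}z^n\,dz=
\begin{cases}1,&n=0,\\0,&n\neq0.\end{cases}
\]
Let $v(0)=-1/u(0)$ and $v(n)=0$ for $n\neq0$. Then $(H_0+v)u=0$.

It remains to see that $0$ lies inside a band. Where $\varphi\neq0$ we have $(D_U^{-1})_{00}=\beta/\varphi$, so
\[
\det D_V=\Big(1+\frac\beta\varphi\Big)\det D_U=-\varphi\,(\varphi+\beta)\prod_{s\neq\pm\one}(s\cdot\mu).
\]
All factors other than $\varphi$ have constant sign on $\T^d$. Hence $\det D_V=\prod_m\lambda_m$ takes both signs, and therefore so does some $\lambda_m$. For this $m$ we have $0\in(a_m,b_m)$.
\end{proof}

\end{document}
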